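\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\title[The Burnside problem and the space of metrics]{Polygons in the space of
  metrics and the Burnside problem for diffeomorphisms and birational maps}
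\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $M$ be a closed, connected manifold of any dimension. We show that a
  group of $C^{1+\alpha}$ diffeomorphisms of $M$ that has finite exponent and
  preserves a probability measure is amenable. In particular, free Burnside
  groups of large odd exponent have no faithful volume-preserving action on
  $M$. The proof applies the CAT(0) inequality to closed polygons in an $L^2$
  space of Riemannian metrics, and then counts the group elements that distort
  a metric little. A non-archimedean form of the count solves the Burnside
  problem for birational maps in characteristic zero: every finitely generated
  periodic group of birational transformations of a variety is finite.
\end{abstract}

\maketitle

\section{Introduction}

This paper applies the nonpositive curvature of the $L^2$ space of Riemannian
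metrics to the Burnside problem for groups of diffeomorphisms. We bound the
rate at which a random word in a group of finite exponent can distort a metric,
and we convert this into a bound on the entropy of the random walk. The outcome
is our main result (Theorem \ref{thm:main} and Corollary \ref{cor:main}). In
its statement, a group has \emph{exponent $N$} if $\gamma^N=e$ for all its
elements, and $B(m,N)$ is the free group of exponent $N$ on $m$ generators.

\begin{theorem*}
  Let $M$ be a closed, connected manifold, and let $0<\alpha\le1$. A subgroup
  of $\Diff^{1+\alpha}(M)$ of finite exponent preserves a Borel probability
  measure on $M$ if and only if it is amenable.

  In particular, if $m\ge2$ and $N\ge665$ is odd, then $B(m,N)$ does not act
  faithfully on $M$ by volume-preserving $C^{1+\alpha}$ diffeomorphisms.
\end{theorem*}

A group is \emph{periodic} if each of its elements has finite order. Schur
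proved that finitely generated periodic linear groups are finite. The Burnside
problem for diffeomorphisms, usually attributed to Farb and Ghys, asks whether
this persists in $\Diff(M)$; see \cite{Fis,HKR}. On surfaces a good deal is
known. Guelman and Liousse treated surfaces of higher genus and
measure-preserving groups on the torus \cite{GL1,GL2}. Hurtado, Kocsard, and
Rodriguez Hertz proved finiteness for area-preserving groups of finite exponent
on $S^2$ \cite{HKR}, and Conejeros obtained related results for homeomorphisms
\cite{Con}. Rebelo and Silva handled certain symplectic four-manifolds
\cite{RS}. All the results we know of restrict either the dimension or the
topology of $M$. They leave open whether the classical infinite periodic
groups $B(m,N)$, with $N$ large and odd, can act faithfully and preserve volume
on a sphere of high dimension.

The theorem settles that question on every closed manifold. It does not prove
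that finitely generated groups of finite exponent in $\Diff^{1+\alpha}(M)$ are
finite. For measure-preserving groups, it reduces that statement to a problem
in which no manifold appears: whether an infinite, finitely generated group of
finite exponent can be amenable. To our knowledge no such group is known.

Our starting point is the work of Clarke \cite{Cla}. He showed that the $L^2$
distance between two Riemannian metrics is computed by integrating a
finite-dimensional distance over $M$. He deduced that the completed space of
metrics is CAT(0), by proving the comparison inequality in each fiber. The
pointwise description gives us two freedoms that we need. We may integrate
against a singular invariant measure, and we may enlarge the base so that it
also records a pair of random group elements $u,v$. The relation $(vu)^N=e$
then becomes a closed polygon whose sides all have the same length, and whose
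short diagonals all have the same length. The CAT(0) inequality forces such a
polygon to turn by a definite angle at every vertex.

Spaces of $L^2$ maps into CAT(0) targets go back to Korevaar and Schoen
\cite{KS}. Reznikov \cite{Rez} and Fisher--Silberman \cite{FS} applied the
space of $L^2$ metrics to group actions by finding fixed points in it. For
Kazhdan groups, the regularity of the resulting invariant metrics has recently
been established in \cite{TZ}. We do not look for a fixed point, and indeed
some free Burnside groups have unbounded actions on Hilbert space \cite{Osa}.

Two ingredients have close precedents. Inequalities for closed polygons in
CAT(0) spaces appear in \cite{Gro2}, and random walks of periodic groups on
CAT(0) spaces are used to prove fixed point theorems in \cite{IK,HIJKW}. We
claim no novelty for the general principle that finite exponent obstructs
linear drift. The idea of bounding the size of a periodic group by the growth
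of its derivatives, through the pigeonhole principle, comes from \cite{HKR}.
There the growth of derivatives is controlled by Pesin theory on surfaces. The
polygon replaces that step, and this is what removes the restriction on the
dimension.

The counting argument also makes sense over a finite place of a number field.
There, a birational map preserves the natural metrics exactly, outside a set of
small measure, so no curvature estimate is required. The count then gives
polynomial growth, and with it a complete answer (Theorem \ref{thm:bir}).

\begin{theorem*}
  Let $X$ be an irreducible variety over a field of characteristic zero. Every
  finitely generated periodic subgroup of $\Bir(X)$ is finite.
\end{theorem*}

This includes the Cremona groups in all dimensions, and it assumes no bound on
the exponent. It was known for regular automorphisms by Bass and Lubotzky
\cite{BL} and for surfaces by Cantat \cite{Can}. The $p$-adic method of Cantat
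and Xie \cite{CX} treats birational actions of groups with a spectral gap
property. We know of no earlier proof in general. We borrow the use of
Minkowski's lemma from \cite{BL}. Using the Lang--Weil estimates to make
birational maps act on most points over a finite field is an idea of Cornulier
\cite{Cor}, which also appears in \cite{CX}.

Section \ref{sec:prelim} collects what we need about spaces of metrics and
random walks. Section \ref{sec:polygons} contains the polygon argument and the
resulting estimate for the distortion of a random word (Theorem
\ref{thm:distortion}). In Section \ref{sec:counting}, we count the elements of
small distortion (Theorem \ref{thm:count}). The two theorems above are proved
in Section \ref{sec:burnside}, and Section \ref{sec:outlook} lists what remains
open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed, connected manifold of dimension $d$, and $g$ is a
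fixed smooth Riemannian metric on $M$.

\subsection{The fibers}

Let $\M_x$ be the set of scalar products on $T_xM$. For $a,b\in\M_x$, let
$\sigma_1,\dots,\sigma_d$ be the singular values of the identity map
$(T_xM,a)\to(T_xM,b)$, and put
\[
  d_x(a,b):=\Big(\sum_{i=1}^d(\log\sigma_i)^2\Big)^{1/2}.
\]
Up to a constant factor, this is the distance of the symmetric space
$GL(d,\R)/O(d)$, which is a CAT(0) space \cite[Ch.~II.10]{BH}. Thus any
$a,b\in\M_x$ have a midpoint $m$, depending continuously on $(x,a,b)$, and
\begin{equation}\label{eq:cn}
  d_x(c,m)^2\le\tfrac12d_x(c,a)^2+\tfrac12d_x(c,b)^2-\tfrac14d_x(a,b)^2
  \qquad\text{for all }c\in\M_x.
\end{equation}
The fiber metric in \cite{Cla} carries an additional volume factor. We leave it
out because our measure will be fixed. On metrics with a given volume form, the
two Riemannian structures agree up to a constant.

\begin{definition}
  The \emph{distortion} of a $C^1$ diffeomorphism $\gamma$ at $x\in M$ is
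  \[
    \rho(\gamma,x):=d_x\big(g(x),(\gamma^*g)(x)\big).
  \]
\end{definition}

Pulling back by a linear isomorphism is an isometry between fibers. For any
two diffeomorphisms $\gamma$ and $t$, we therefore have
\begin{equation}\label{eq:step}
  d_x\big((\gamma^*g)(x),((t\gamma)^*g)(x)\big)=\rho(t,\gamma x).
\end{equation}
The triangle inequality and the definition of $d_x$ give
\begin{equation}\label{eq:subadd}
  \rho(t\gamma,x)\le\rho(t,\gamma x)+\rho(\gamma,x),\qquad
  \|(D_x\gamma)^{\pm1}\|_g\le e^{\rho(\gamma,x)}.
\end{equation}

\subsection{$L^2$ spaces of metrics}

Let $(Z,P)$ be a probability space with a measurable map $\pi:Z\to M$. A
\emph{metric over $Z$} is a measurable choice of $p(z)\in\M_{\pi(z)}$ that
stays at bounded distance from $g(\pi(z))$. We identify metrics that agree
almost everywhere, and we call the resulting set $\M(Z)$. In the notation of
\cite{Cla}, its distance function is
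\[
  \Omega_2(p,q):=\Big(\int_Z d_{\pi(z)}\big(p(z),q(z)\big)^2\,dP(z)\Big)^{1/2}.
\]
The \emph{midpoint} of two elements of $\M(Z)$ is their pointwise midpoint. As
in \cite[\S5]{Cla}, the comparison inequality passes from the fibers to the
space of sections.

\begin{proposition}\label{prop:cat}
  Let $p,p',q\in\M(Z)$, and let $m$ be the midpoint of $p$ and $p'$. Then
  \begin{align}
    \Omega_2(q,m)^2&\le\tfrac12\Omega_2(q,p)^2+\tfrac12\Omega_2(q,p')^2
      -\tfrac14\Omega_2(p,p')^2,\label{eq:CN}\\
    \Omega_2(q,m)&\le\tfrac12\Omega_2(q,p)+\tfrac12\Omega_2(q,p').
      \label{eq:convex}
  \end{align}
\end{proposition}

\begin{proof}
  Integrating \eqref{eq:cn} over $Z$ gives \eqref{eq:CN}. Inserting
  $\Omega_2(p,p')\ge|\Omega_2(q,p)-\Omega_2(q,p')|$ into \eqref{eq:CN} gives
  \eqref{eq:convex}.
\end{proof}

\subsection{Random walks}

Let $\mu$ be a probability measure with finite support $S$ on a group
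$\Gamma$. Let $s_1,s_2,\dots$ be independent with law $\mu$, and put $w_0:=e$
and $w_n:=s_n\cdots s_1$. The law of $w_n$ is the convolution power $\mu^{*n}$,
and its entropy is
\[
  H(\mu^{*n}):=-\sum_\gamma\mu^{*n}(\gamma)\log\mu^{*n}(\gamma).
\]
We use the following standard criterion.

\begin{lemma}\label{lem:kesten}
  Suppose that $\mu$ is symmetric, that $S$ generates $\Gamma$, and that
  $H(\mu^{*n})=o(n)$. Then $\Gamma$ is amenable.
\end{lemma}

\begin{proof}
  By symmetry and Jensen's inequality,
  \[
    \mu^{*2n}(e)=\sum_\gamma\mu^{*n}(\gamma)^2\ge\exp\big(-H(\mu^{*n})\big).
  \]
  Hence $\mu^{*2n}(e)^{1/2n}\to1$. By Kesten's theorem \cite{Kes}, this is
  equivalent to amenability.
\end{proof}

\section{Closed polygons in the space of metrics}\label{sec:polygons}

In this section, $\Gamma\le\Diff^1(M)$ has exponent $N\ge2$ and preserves a
Borel probability measure $\nu$. We fix a finitely supported probability
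measure $\mu$ on $\Gamma$. The point $x$ is random with law $\nu$ and is
independent of the walk. We will estimate the two quantities
\[
  a_n:=\big(\E\,\rho(w_n,x)^2\big)^{1/2},\qquad
  A_n:=\max_{0\le k\le n}\rho(w_k,x).
\]
By \eqref{eq:subadd}, each is at most a constant times $n$. We will improve
this to $n^\beta$, in mean square, where
\begin{equation}\label{eq:beta}
  \beta:=1+\tfrac12\log_2\Big(1-\frac1{(2N-1)^2}\Big).
\end{equation}
Since $N\ge2$, we have $\frac12<\beta<1$.

\subsection{The doubling inequality}

The first lemma says that a closed polygon cannot be nearly straight at all of
its vertices.

\begin{lemma}\label{lem:polygon}
  Let $p_0,\dots,p_k\in\M(Z)$ with $p_k=p_0$. Suppose that for $0<j<k$, the
  point $p_j$ is within distance $\eta$ of the midpoint of $p_{j-1}$ and
  $p_{j+1}$. Then $\Omega_2(p_0,p_1)\le(k-1)\eta$.
\end{lemma}

\begin{proof}
  Put $r_j:=\Omega_2(p_0,p_j)$. By \eqref{eq:convex},
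  \[
    r_j\le\eta+\tfrac12(r_{j-1}+r_{j+1})\qquad\text{for }0<j<k.
  \]
  The sequence $j(k-j)\eta$ satisfies this relation with equality. Hence
  $r_j-j(k-j)\eta$ is a convex sequence that vanishes at $j=0$ and $j=k$, and
  so it is nonpositive. Take $j=1$.
\end{proof}

We now build a polygon to which the lemma applies. Invariance of $\nu$ is what
makes all of its vertices look alike.

\begin{proposition}\label{prop:doubling}
  For every $n\ge1$, we have $a_{2n}\le2^\beta a_n$.
\end{proposition}

\begin{proof}
  Let $Z:=S^n\times S^n\times M$, where $S^n\subset\Gamma$ is the support of
  $\mu^{*n}$. Give $Z$ the measure $\mu^{*n}\times\mu^{*n}\times\nu$ and the
  projection $\pi(u,v,x):=x$. Define elements $\gamma_j=\gamma_j(u,v)$ of
  $\Gamma$ by
  \[
    \gamma_0:=e,\qquad\gamma_{j+1}:=t_j\gamma_j,\qquad
    t_j:=\begin{cases}u,&j\text{ even},\\ v,&j\text{ odd}.\end{cases}
  \]
  Define $p_j\in\M(Z)$ by $p_j(u,v,x):=(\gamma_j^*g)(x)$. Since
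  $\gamma_{2N}=(vu)^N=e$, we have $p_{2N}=p_0$.

  For each fixed pair $(u,v)$, the diffeomorphism $\gamma_j$ preserves $\nu$.
  Using \eqref{eq:step} and integrating first in $x$, we find
  \[
    \Omega_2(p_j,p_{j+1})^2=\E\,\rho(t_j,\gamma_jx)^2
    =\E\,\rho(t_j,x)^2=a_n^2.
  \]
  The product $t_jt_{j-1}$ is either $uv$ or $vu$, and both have law
  $\mu^{*2n}$. The same computation therefore gives
  \[
    \Omega_2(p_{j-1},p_{j+1})^2=\E\,\rho(t_jt_{j-1},\gamma_{j-1}x)^2=a_{2n}^2.
  \]
  By \eqref{eq:CN}, each $p_j$ with $0<j<2N$ lies within
  $\eta:=(a_n^2-\frac14a_{2n}^2)^{1/2}$ of the midpoint of its two neighbors.
  Lemma \ref{lem:polygon} gives $a_n\le(2N-1)\eta$. After squaring, this reads
  \[
    a_{2n}^2\le4\Big(1-\frac1{(2N-1)^2}\Big)a_n^2=2^{2\beta}a_n^2.\qedhere
  \]
\end{proof}

\subsection{Distortion along the whole path}

To control $w_n$ on a neighborhood of $x$, we need to control the distortion at
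all intermediate times. A dyadic decomposition gives this with no loss in the
exponent.

\begin{theorem}\label{thm:distortion}
  There is a constant $C$ such that $\E A_n\le Cn^\beta$ for all $n\ge1$.
\end{theorem}

\begin{proof}
  Choose $r\ge0$ with $n\le2^r<2n$. For $0\le i\le r$, divide $(0,2^r]$ into
  $2^{r-i}$ intervals of length $2^i$. For such an interval $I=(k,l]$, put
  \[
    X_I:=\rho(s_l\cdots s_{k+1},\,w_kx).
  \]
  The point $w_kx$ has law $\nu$ and is independent of $s_{k+1},\dots,s_l$.
  Hence $X_I$ has $L^2$ norm $a_{2^i}$, which is at most $2^{i\beta}a_1$ by
  Proposition \ref{prop:doubling}. Let $Y_i$ be the maximum of $X_I$ over the
  intervals of length $2^i$. Bounding $Y_i^2$ by the sum of the $X_I^2$, we get
  \[
    \E Y_i\le2^{(r-i)/2}\,2^{i\beta}a_1.
  \]

  Each interval $(0,k]$ with $k\le2^r$ is a disjoint union of these intervals,
  with at most one of each length. By \eqref{eq:subadd}, it follows that
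  $A_n\le\sum_iY_i$. Since $\beta>\frac12$,
  \[
    \E A_n\le a_12^{r/2}\sum_{i=0}^r2^{i(\beta-1/2)}\le C'2^{r\beta}
    \le Cn^\beta.\qedhere
  \]
\end{proof}

\section{Counting elements of small distortion}\label{sec:counting}

In this section, $\Gamma\le\Diff^{1+\alpha}(M)$ has exponent $N$, and
$S\subset\Gamma$ is finite. No invariant measure is involved. We will show that
a word of small distortion is nearly affine on a ball of controlled radius, and
that two words with nearly the same affine part are equal in $\Gamma$. Norms in
charts are Euclidean norms and the associated operator norms.

\subsection{Periodic maps that are close to the identity}

The next lemma is an elementary $C^1$ form of Newman's theorem \cite{New}. Its
hypotheses are invariant under scaling, so it applies on very small balls.

\begin{lemma}\label{lem:newman}
  Let $f\in\Diff^1(M)$ satisfy $f^N=\id$. Suppose that, in some chart, $f$ is
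  defined on the closed ball $B$ of radius $R$ about $x$, and that
  \[
    |f(x)-x|\le\frac R{4N},\qquad\|Df-I\|\le\frac1{4N}\quad\text{on }B.
  \]
  Then $f=\id$.
\end{lemma}

\begin{proof}
  On $B$ we have $|f(z)-z|\le R/(2N)$. So if $|z-x|\le R/2$, the points
  $z_j:=f^j(z)$ lie in $B$ for $0\le j\le N$. Put $\Delta_j:=z_{j+1}-z_j$. The
  map $f-\id$ has Lipschitz constant at most $1/(4N)$ on $B$, so
  $|\Delta_{j+1}-\Delta_j|\le|\Delta_j|/(4N)$. For $0\le j<N$, this yields
  \[
    |\Delta_j-\Delta_0|\le\Big(\big(1+\tfrac1{4N}\big)^j-1\Big)|\Delta_0|
    \le\tfrac12|\Delta_0|.
  \]
  But $\sum_{j<N}\Delta_j=z_N-z_0=0$. Hence $N|\Delta_0|\le\frac N2|\Delta_0|$,
  and $f(z)=z$.

  It follows that the closed set $\{z\in M\mid f(z)=z,\ D_zf=\id\}$ is
  nonempty. The hypotheses of the lemma hold on a small ball about each of its
  points, so this set is also open. Since $M$ is connected, it is all of $M$.
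\end{proof}

\subsection{Words of small distortion}

Fix finitely many charts whose unit balls cover $M$, each of them defined on a
neighborhood of the closed ball of radius $2$ in $\R^d$. To every $y\in M$,
assign one chart whose unit ball contains $y$. We call this the \emph{chart of
$y$}, and we identify $y$ with its coordinate vector there.

By compactness, there are constants $C_0,K\ge1$ and $0<r_0\le1$ with the
following properties. On the balls of radius $2$, the Euclidean norm and the
norm of $g$ differ by a factor of at most $C_0$. For all $s\in S$ and $y\in M$,
the expression of $s$ in the charts of $y$ and $sy$ is defined for
$|z-y|\le r_0$, and there it satisfies
\begin{equation}\label{eq:holder}
  \|Ds(z)-Ds(y)\|\le K|z-y|^\alpha.
\end{equation}

\begin{definition}
  For $n\ge1$ and $A\ge0$, let $W(n,A)\subset\Gamma$ be the set of products
  $\gamma=s_n\cdots s_1$, with $s_i\in S$, for which some $x\in M$ satisfies
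  \[
    \rho(s_k\cdots s_1,x)\le A\qquad\text{for all }1\le k\le n.
  \]
  We call such an $x$ a \emph{base point} for $\gamma$.
\end{definition}

Given $n$ and $A$, we set
\begin{equation}\label{eq:constants}
  L:=C_0^2e^A,\qquad\theta:=\frac1{20N},\qquad
  r:=r_0\Big(\frac\theta{4KnL^3}\Big)^{1/\alpha},\qquad
  \epsilon:=\frac{\theta r}{8L}.
\end{equation}

\begin{lemma}\label{lem:affine}
  Let $\gamma\in W(n,A)$ have base point $x$. Put $y:=\gamma x$, and let $D$ be
  the matrix of $D_x\gamma$ in the charts of $x$ and $y$. Then
  $\|D^{\pm1}\|\le L$, and in these charts
  \[
    \gamma(x+v)=y+D\,\Phi(v)\qquad\text{for }|v|\le r,
  \]
  where $\Phi$ is $C^1$, $\Phi(0)=0$, and $\|d\Phi-I\|\le\theta$.
\end{lemma}

\begin{proof}
  Put $x_k:=s_k\cdots s_1x$, and let $D_k$ be the matrix of
  $D_x(s_k\cdots s_1)$ in the charts of $x$ and $x_k$. Thus $D_0=I$ and
  $D_n=D$. By \eqref{eq:subadd}, we have $\|D_k^{\pm1}\|\le L$. Since
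  $2Lr\le r_0$, the maps
  \[
    \varphi_k(v):=D_k^{-1}\big(s_k(x_{k-1}+D_{k-1}v)-x_k\big)
  \]
  are defined for $|v|\le2r$. They fix $0$, and their derivatives satisfy
  \[
    d\varphi_k(v)-I
    =D_k^{-1}\big(Ds_k(x_{k-1}+D_{k-1}v)-Ds_k(x_{k-1})\big)D_{k-1}.
  \]
  By \eqref{eq:holder} and \eqref{eq:constants},
  \[
    \|d\varphi_k-I\|\le KL^2(2Lr)^\alpha\le2KL^3r^\alpha\le\frac\theta{2n}.
  \]
  Now $(1+\frac\theta{2n})^n\le1+\theta\le2$. By induction on $k$, the
  composition $\varphi_k\circ\dots\circ\varphi_1$ therefore maps the ball of
  radius $r$ into the ball of radius $2r$. Its derivative differs from $I$ by
  at most $(1+\frac\theta{2n})^k-1\le\theta$. The map
  $\Phi:=\varphi_n\circ\dots\circ\varphi_1$ has the required properties.
\end{proof}

We can now combine the last two lemmas.

\begin{lemma}\label{lem:equal}
  Let $\gamma,\gamma'\in W(n,A)$, with data $(x,y,D)$ and $(x',y',D')$ as in
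  Lemma \ref{lem:affine}. Suppose that $x$ and $x'$ have the same chart, that
  $y$ and $y'$ have the same chart, and that
  \[
    |x-x'|\le\epsilon,\qquad|y-y'|\le\epsilon,\qquad\|D-D'\|\le\epsilon.
  \]
  Then $\gamma=\gamma'$.
\end{lemma}

\begin{proof}
  Let $\Phi$ and $\Phi'$ be the maps that Lemma \ref{lem:affine} provides for
  $\gamma$ and $\gamma'$. By the contraction principle, $\Phi'$ has a $C^1$
  inverse $\Psi$ defined on the ball of radius $r/2$. It satisfies $\Psi(0)=0$
  and $\|d\Psi-I\|\le2\theta$.

  Consider the affine map $T(z):=(D')^{-1}(y-y'+Dz)$. We have
  \[
    |T(0)|\le L\epsilon=\frac{\theta r}8,\qquad\|dT-I\|\le L\epsilon\le\theta.
  \]
  For $|v|\le r/4$, it follows that
  $|T(\Phi(v))|\le\theta r/8+(1+\theta)^2r/4<r/2$. Hence
  $f:=(\gamma')^{-1}\gamma$ is given in the chart of $x$ by
  \[
    f(x+v)=x'+\Psi\big(T(\Phi(v))\big)\qquad\text{for }|v|\le R:=r/4.
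  \]
  On this ball,
  \[
    \|Df-I\|\le(1+2\theta)(1+\theta)^2-1\le5\theta=\frac1{4N}.
  \]
  At its center,
  \[
    |f(x)-x|\le\epsilon+(1+2\theta)\frac{\theta r}8\le5\theta R=\frac R{4N}.
  \]
  Since $f\in\Gamma$, we have $f^N=\id$. Lemma \ref{lem:newman} gives $f=\id$.
\end{proof}

This brings us to the goal of the section. Note that the length of the words
enters only through its logarithm.

\begin{theorem}\label{thm:count}
  There is a constant $C$ such that, for all $n\ge1$ and $A\ge0$,
  \[
    |W(n,A)|\le\exp\big(C(1+A+\log n)\big).
  \]
\end{theorem}

\begin{proof}
  Choose a word and a base point for each element of $W(n,A)$. For each of the
  finitely many pairs of charts, the resulting data satisfy $|x|\le1$,
  $|y|\le1$, and $\|D\|\le L$. This set of triples can be divided into at most
  $(C_1L/\epsilon)^{2d+d^2}$ pieces on which each of the three entries varies
  by at most $\epsilon$, where $C_1$ depends only on $d$. By Lemma
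  \ref{lem:equal}, each piece contains the data of at most one element of
  $\Gamma$. Finally, \eqref{eq:constants} shows that $\log(L/\epsilon)$ is at
  most a constant times $1+A+\log n$.
\end{proof}

\section{The Burnside problem}\label{sec:burnside}

\subsection{Diffeomorphisms}

By Theorem \ref{thm:distortion}, a random word of length $n$ usually lies in
$W(n,A)$ with $A$ of order $n^\beta$. By Theorem \ref{thm:count}, that set is
small. Together they give the following.

\begin{theorem}\label{thm:main}
  Let $M$ be a closed, connected manifold, and let
  $\Gamma\le\Diff^{1+\alpha}(M)$ have exponent $N\ge2$. Let $\beta<1$ be given
  by \eqref{eq:beta}. The following are equivalent.
  \begin{enumerate}
  \item $\Gamma$ preserves a Borel probability measure on $M$.
  \item For every finitely supported probability measure $\mu$ on $\Gamma$,
    there is a constant $C$ with $H(\mu^{*n})\le Cn^\beta$ for all $n\ge1$.
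  \item $\Gamma$ is amenable.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Assume (1), and let $S$ be the support of $\mu$. With $A_n$ as in Section
  \ref{sec:polygons}, put $J:=\lceil A_n\rceil$. By \eqref{eq:subadd}, the
  random integer $J$ takes at most $C_1n$ values. On the event $J=j$, we have
  $w_n\in W(n,j)$. Theorems \ref{thm:count} and \ref{thm:distortion} now give
  \[
    H(\mu^{*n})\le H(J)+H(w_n\mid J)
    \le\log(C_1n)+C_2\big(1+\E J+\log n\big)\le Cn^\beta.
  \]
  This is (2).

  If (2) holds, then every finitely generated subgroup of $\Gamma$ is amenable
  by Lemma \ref{lem:kesten}, and this implies (3). Finally, an amenable group
  of homeomorphisms of a compact space always preserves a probability measure,
  so (3) implies (1).
\end{proof}

\begin{corollary}\label{cor:main}
  Consider actions on a closed, connected manifold by $C^{1+\alpha}$
  diffeomorphisms that preserve a probability measure, for instance the one
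  given by a volume form or a symplectic form.
  \begin{enumerate}
  \item If $m\ge2$ and $N$ has an odd divisor $N'\ge665$, then no such action
    of $B(m,N)$ is faithful.
  \item Every such action of a group of finite exponent with Kazhdan's property
    \textup{(T)} has finite image.
  \item Every such action of a non-amenable simple group of finite exponent is
    trivial.
  \end{enumerate}
\end{corollary}

\begin{proof}
  In each case the image of the action is amenable, by Theorem \ref{thm:main}.
  Adian \cite{Adi} proved that $B(m,N')$ is not amenable when $m\ge2$ and
  $N'\ge665$ is odd. It is a quotient of $B(m,N)$, so $B(m,N)$ is not amenable
  either, which gives (1). Statement (2) holds because an amenable quotient of
  a discrete Kazhdan group is finite. For (3), the kernel is a nontrivial
  normal subgroup.
\end{proof}

\subsection{Birational maps}

We now repeat the count of Section \ref{sec:counting} at a large prime $p$. The
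small balls are replaced by local rings with residue field $\F_p$. The role of
Lemma \ref{lem:newman} is played by the following version of Minkowski's lemma
(compare \cite{BL}).

\begin{lemma}\label{lem:minkowski}
  Let $(\Oo,\mm)$ be a regular local ring with residue field $\F_p$, where
  $p\ge3$ and $p\notin\mm^2$. If an automorphism $f$ of $\Oo$ has finite order
  and acts trivially on $\mm/\mm^2$, then $f=\id$.
\end{lemma}

\begin{proof}
  Suppose not. Passing to a power, we may assume that $f$ has prime order
  $\ell$. Since $\Oo$ is regular, the $\mm$-adic order $\ord$ is a valuation.
  We have $\ord\ell=1$ if $\ell=p$, and $\ord\ell=0$ otherwise.

  Put $\delta:=f-\id$. Because $\Oo=\Z+\mm$, the map $\delta$ does not vanish
  on $\mm$. Choose $a\in\mm$ minimizing $\ord\delta a$, and write the minimum
  as $k+1$. By hypothesis, $k\ge1$. The identity
  $\delta(bc)=\delta(b)f(c)+b\,\delta(c)$ shows that
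  $\delta(\mm^j)\subset\mm^{j+k}$ for all $j\ge1$. Now expand
  \[
    0=f^\ell(a)-a
    =\ell\,\delta a+\sum_{i=2}^{\ell-1}\binom\ell i\delta^ia+\delta^\ell a.
  \]
  The first term has order exactly $\ord\ell+k+1$. Each term of the sum has
  order at least $\ord\ell+2k+1$. The last term has order at least $\ell k+1$,
  and $(\ell-1)k>\ord\ell$ because $p\ge3$. So the first term has strictly
  smaller order than all the others, which is a contradiction.
\end{proof}

The base points will be supplied by the next lemma, which is a standard
consequence of the Lang--Weil estimates.

\begin{lemma}\label{lem:points}
  Let $F$ be a finitely generated field over $\Q$, of transcendence degree
  $q\ge1$, and let $S$ be a finite set of automorphisms of $F$. There are a
  constant $C\ge1$ and a set $\mathcal P$ of odd primes, of positive natural
  density, with the following property. For each $p\in\mathcal P$, there are
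  sets $Y_p\subset V_p$ of local subrings of $F$ such that:
  \begin{enumerate}
  \item each $(\Oo,\mm)\in V_p$ is regular of dimension $q+1$, has fraction
    field $F$ and residue field $\F_p$, and satisfies $p\notin\mm^2$;
  \item $\frac12p^q\le|V_p|\le Cp^q$ and $|Y_p|\le Cp^{q-1}$;
  \item $s(\Oo)\in V_p$ for all $s\in S$ and $\Oo\in V_p\setminus Y_p$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose a finitely generated ring $R$ with fraction field $F$. After inverting
  one element, we may assume that $U:=\Spec R$ is smooth over $\Z$, of relative
  dimension $q$. Each $s\in S$ defines a birational self-map of $U$, which is an
  isomorphism between two dense open subsets. Hence there is a nonzero
  $h\in R$ such that, at every point of $U$ where $h$ does not vanish, each
  $s\in S$ carries the local ring onto the local ring of some point of $U$.

  Let $V_p$ be the set of local rings of $U$ at the points with residue field
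  $\F_p$. Let $Y_p$ be the subset corresponding to the zeros of $h$. Smoothness
  gives (1). An isomorphism of local rings preserves the residue field, so (3)
  holds.

  Let $F_0$ be the algebraic closure of $\Q$ in $F$. It is a number field.
  Since $R$ is normal, it contains the ring of integers $R_0$ of $F_0$, and the
  generic fiber of $U\to\Spec R_0$ is geometrically irreducible. Therefore all
  but finitely many closed fibers are geometrically irreducible of dimension
  $q$, and $h$ does not vanish identically on them. These fibers, and the zero
  sets of $h$ in them, are defined by a fixed system of equations. The
  Lang--Weil estimates \cite{LW} then give $p^q+O(p^{q-1/2})$ rational points
  on each such fiber with residue field $\F_p$. They also give $O(p^{q-1})$
  zeros of $h$ on it, and both implied constants are uniform. This proves (2)
  for all large primes that split completely in $F_0$. By Chebotarev's theorem,
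  these primes have positive natural density.
\end{proof}

In the language of the earlier sections, (3) says that a generator has no
distortion outside a set of relative measure $O(1/p)$. A word of length $n$ will
thus have a base point as soon as $p$ is a large multiple of $n$.

\begin{theorem}\label{thm:bir}
  Let $X$ be an irreducible variety over a field $k$ of characteristic zero.
  Every finitely generated periodic subgroup $\Gamma\le\Bir(X)$ is finite.
\end{theorem}

\begin{proof}
  We view $\Gamma$ as a group of $k$-automorphisms of the function field
  $k(X)=k(\xi_1,\dots,\xi_m)$. Let $S$ be a finite symmetric generating set
  containing $e$. Write each $s(\xi_i)$ as a rational expression in
  $\xi_1,\dots,\xi_m$ with coefficients in $k$. Let $F$ be the field generated
  over $\Q$ by these coefficients and the $\xi_i$. Then $F$ is finitely
  generated and $\Gamma$-invariant, and $\Gamma$ acts faithfully on it. If $F$
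  is a number field, we are done. Otherwise we apply Lemma \ref{lem:points}.

  Let $n$ be large. Since $\mathcal P$ has positive natural density, it
  contains a prime $p$ with $3Cn\le p\le6Cn$. Consider an element
  $\gamma=s_n\cdots s_1$, with $s_i\in S$. Starting from $\Oo\in V_p$, the
  rings $s_j\cdots s_1(\Oo)$ remain in $V_p$ up to and including the first time
  that one of them lies in $Y_p$. For each $j$, at most $|Y_p|$ choices of
  $\Oo$ satisfy $s_j\cdots s_1(\Oo)\in Y_p$. Moreover,
  \[
    n|Y_p|\le Cnp^{q-1}\le\tfrac13p^q<|V_p|.
  \]
  So some $\Oo\in V_p$ avoids $Y_p$ at all times $0\le j<n$, and then
  $\gamma(\Oo)\in V_p$.

  For each $\gamma\in S^n$, choose such a ring $(\Oo,\mm)$ and record three
  data: the ring $\Oo$, the ring $\gamma(\Oo)$, and the induced $\F_p$-linear
  map
  \[
    \mm/\mm^2\longrightarrow\gamma(\mm)/\gamma(\mm)^2.
  \]
  Suppose that $\gamma$ and $\gamma'$ have the same data. Then
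  $f:=(\gamma')^{-1}\gamma$ is an automorphism of $\Oo$ that acts trivially on
  $\mm/\mm^2$. It has finite order, because $\Gamma$ is periodic. By Lemma
  \ref{lem:minkowski}, $f$ is the identity on $\Oo$, and hence on $F$. Thus the
  data determine $\gamma$, and
  \[
    |S^n|\le|V_p|^2\,p^{(q+1)^2}\le C^2(6Cn)^{2q+(q+1)^2}.
  \]

  Hence $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gro1}, it has
  a nilpotent subgroup of finite index. That subgroup is finitely generated and
  periodic, so it is finite, and therefore $\Gamma$ is finite.
\end{proof}

\section{Outlook}\label{sec:outlook}

The two parts of Section \ref{sec:burnside} differ in one respect. For
birational maps we found base points with no distortion, and the count gave
polynomial growth. For diffeomorphisms we only found distortion of order
$n^\beta$. By Theorem \ref{thm:count} and Gromov's theorem, finiteness would
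follow if every word of length $n$ had a base point with distortion
$O(\log n)$. It would also follow from a purely algebraic statement: that a
finitely generated group of finite exponent satisfying condition (2) of Theorem
\ref{thm:main} is finite. We have not proved either statement.

A second question is whether every group of finite exponent in
$\Diff^{1+\alpha}(M)$ preserves a probability measure. A positive answer would
remove the hypothesis on the measure from Corollary \ref{cor:main}. The full
diffeomorphism group does act isometrically on Clarke's completion of the
manifold of metrics. However, it fixes the zero tensor, so its orbits there are
bounded, and our argument gives no information.

Finally, one may ask about periodic groups of diffeomorphisms of unbounded
exponent, and about birational maps in positive characteristic. In the first
case, the polygons of Section \ref{sec:polygons} have an unbounded number of
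sides, and Lemma \ref{lem:newman} is no longer uniform. In the second case,
Lemma \ref{lem:minkowski} has no analog for automorphisms of order $p$.

\end{document}
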